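\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fto}{\stackrel{\mathcal{F}}{\longrightarrow}}
\newcommand{\rstr}{\:\mbox{\rule{0.1ex}{1.2ex}\rule{1.1ex}{0.1ex}}\:}

\begin{document}

\title[Systolically Extremal Spaces]{Intrinsic Flat Convergence and\\ Systolically Extremal Spaces}
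\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Gromov's systolic variational problem has a solution in every dimension: the systolic volume of each nonzero integral homology class of a group is attained by a compact geodesic integral current space. The systolic loops of this space are equidistributed and isotropic. On an oriented essential manifold of dimension at least three, every minimizing sequence of metrics subconverges to an extremal space in the intrinsic flat sense, once large distances are truncated. We deduce that in each dimension only finitely many numbers below any given bound occur as systolic volumes of homology classes. The starting point is a theorem on covering spaces. Although covers need not converge under intrinsic flat convergence, we show that the fundamental class in group homology passes to the limit whenever the systoles are bounded below.
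\end{abstract}

\maketitle

\section{Introduction}

Covering spaces are well behaved under Gromov--Hausdorff convergence. Sormani and Wei proved that if compact length spaces converge to a compact limit, then their $\delta$-covers subconverge and their covering spectra converge \cite{SWei1,SWei2}. However, sequences that arise in variational problems usually have no curvature bound and no Gromov--Hausdorff limit. The intrinsic flat convergence of Sormani and Wenger \cite{SW} is better suited to them, since by Wenger's Compactness Theorem \cite{W2} bounds on volume and diameter already produce a limit.

In \cite{SS}, Sinaei and Sormani showed how much is lost in exchange. Under intrinsic flat convergence a nontrivial fundamental group can disappear, spheres can converge to $\mathbb{S}^1\times\mathbb{S}^3$, and infinite covers can fail to have a convergent subsequence. They proved a convergence theorem for $\delta$-covers of a fixed finite order, and asked for a part of the covering data that behaves better \cite[Question 5.3]{SS}. Here we identify such a part, for covers of any order, and use it to solve an existence problem in systolic geometry.

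Throughout, $n\ge2$ and homology has integer coefficients. For a closed connected oriented $n$-manifold $M$, we write $[M]\in H_n(\pi_1M)$ for the image of the fundamental class, and call $M$ \emph{essential} if $[M]\ne0$. The \emph{systole} $\sys(M,g)$ is the least length of a noncontractible loop. More generally, a principal $G$-covering of a geodesic space has a systole, the least length of a loop that lifts to an open path. A cycle in the base of such a $G$-cover has a class in $H_n(G)$. Since intrinsic flat limits need not be geodesic, we extend these notions to compact metric spaces in Section~\ref{sec-chains}.

\begin{thm}\label{thm-cover}
Suppose $M_j$ are closed connected oriented Riemannian $n$-manifolds with $\sys(M_j)\ge1$, and $M_j\Fto M_\infty=(X,d,T)$ with $X$ precompact. If $M_\infty={\bf0}$, then $M_j$ is inessential for all large $j$. Otherwise there are a finitely presented group $\Gamma$ and a $\Gamma$-cover of $\bar X$ of systole at least $1$, both depending only on $M_\infty$, with the following property. If $b\in H_n(\Gamma)$ is the class of $T$, then for all large $j$ there is a homomorphism
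\[
\varphi_j:\Gamma\to\pi_1(M_j)\quad\text{with}\quad \varphi_{j*}b=[M_j].
\]
In particular, if $M_\infty$ is a closed Riemannian manifold and the $M_j$ are aspherical, then there is a map $M_\infty\to M_j$ of degree one for all large $j$.
\end{thm}

No curvature or volume bound is assumed, and the systole suffers no loss in the limit. This is what is needed for the problem of minimizing volume with the systole held fixed. The \emph{systolic volume} of $M$ is
\[
\sigma(M)=\inf_g\frac{\vol(M,g)}{\sys(M,g)^n}.
\]
Gromov proved that it is positive when $M$ is essential \cite{G}. He also defined the systolic volume $\sigma(G,a)$ of a class $a\in H_n(G)$, by minimizing over the Riemannian pseudomanifolds that represent $a$. For $n\ge3$, Babenko and Brunnbauer showed that $\sigma(M)=\sigma(\pi_1M,[M])$ \cite{Ba,Br,BB}.

The existence and structure of minimizers have been studied mainly for surfaces. Gromov introduced generalized extremal metrics in that case \cite[Section 5]{G}, and Calabi investigated their systolic geodesics \cite{Ca}. See also \cite{KS} for nonpositively curved surfaces and \cite{IMV} for recent work on metric surfaces. In higher dimensions, Gromov constructed almost minimizing cycles with lower bounds on the volumes of balls \cite[6.4.A]{G}. Babenko and Balacheff found a pseudomanifold on which the infimum over metrics equals $\sigma(G,a)$ \cite{BB}. We know of no earlier theorem in dimension above two which produces a space attaining the infimum.

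We measure the volume of an integral current with the \emph{inscribed Riemannian volume}. Almost every tangent space carries a norm, whose John ellipsoid defines an inner product $g$, and $\vol$ is the volume of $g$ counted with multiplicity. On a Riemannian manifold this is the usual volume.

\begin{thm}\label{thm-exist}
Let $G$ be a group and $0\ne a\in H_n(G)$. There are a compact geodesic integral current space $(X,d,T)$ with $\partial T=0$ and a $G$-cover of $X$ of systole $1$, such that $T$ has class $a$ and
\[
\vol(T)=\sigma(G,a).
\]
Every ball in $X$ of radius $t\le1/12$ has volume at least $\lambda_nt^n$, where $\lambda_n>0$ depends only on $n$.
\end{thm}

We call such a space \emph{extremal}, and we use the same word when it is not geodesic (Definition~\ref{def-extremal}). By Proposition~\ref{prop-relax}, no compact integral current space representing $a$ has a smaller systolic ratio. Extremal spaces are the limits of arbitrary minimizing sequences:

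\begin{thm}\label{thm-minseq}
Let $M$ be a closed oriented essential manifold of dimension $n\ge3$. Let $g_j$ be Riemannian metrics with $\sys(M,g_j)\ge1$ and $\vol(M,g_j)\to\sigma(M)$, and fix $D\ge1$. Then a subsequence of $(M,\min\{d_{g_j},D\})$ converges in the intrinsic flat sense to a compact extremal space for $(\pi_1M,[M])$, and the volume measures converge weakly.
\end{thm}

If the diameters are bounded, one may choose $D$ so that nothing is truncated. Example~\ref{ex-splines} shows that the theorem is false for Gromov--Hausdorff convergence.

Babenko and Balacheff studied how systolic volumes are distributed on the real line. For $n\ge3$ they proved that the gaps between the values are bounded, and that infinitely many irreducible classes of distinct groups have bounded systolic volume \cite[Proposition I and Theorem II]{BB}. Finiteness theorems were known within special families, such as hyperbolic manifolds \cite{Sa}; see also \cite{Ch,BBB}. We show that the set of values is locally finite, with no restriction on the group.

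\begin{thm}\label{thm-discrete}
For every $n\ge2$ and $V>0$ there are finitely many pairs $(\Gamma_i,b_i)$, with $\Gamma_i$ finitely presented and $b_i\in H_n(\Gamma_i)$, such that the following holds. If $0\neq a\in H_n(G)$ and $\sigma(G,a)\le V$, then for some $i$ there is a homomorphism $\Gamma_i\to G$ sending $b_i$ to $a$, and
\[
\sigma(G,a)=\sigma(\Gamma_i,b_i).
\]
Moreover, every sequence of geodesic extremal spaces of volume at most $V$ has a subsequence which converges to a geodesic extremal space in both the intrinsic flat and the Gromov--Hausdorff sense.
\end{thm}

Along such a subsequence the results of \cite{SWei1,SWei2} apply, so the covering spectra do converge. The first part of the theorem gives a curvature free analogue of the discreteness of hyperbolic volumes in dimensions at least four:

\begin{cor}\label{cor-discrete}
For $n\ge3$, the systolic volumes of closed oriented essential $n$-manifolds form a closed discrete subset of $\R$. In particular, the best constant in Gromov's systolic inequality for these manifolds is the systolic volume of one of them, and it is an isolated value.
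\end{cor}

Finally we derive the Euler--Lagrange equation of the problem. Conditions of this kind were found for surfaces by Bavard \cite{Bav} and Calabi \cite{Ca}. A \emph{systolic loop} in an extremal space is a unit speed loop $\gamma:\R/\Z\to X$ which lifts to an open path.

\begin{thm}\label{thm-equi}
Let $X$ be a geodesic extremal space with volume measure $\mu$ and total volume $\sigma$. There is a probability measure $m$ on the systolic loops such that, for all continuous $\phi$ and Lipschitz $f$ on $X$,
\begin{align*}
\int\!\!\int_0^1\phi(\gamma(t))\,dt\,dm(\gamma)&=\frac1\sigma\int_X\phi\,d\mu,\\
\int\!\!\int_0^1\phi(\gamma(t))\,\big((f\circ\gamma)'(t)\big)^2\,dt\,dm(\gamma)&=\frac1{n\sigma}\int_X\phi\,|df|_g^2\,d\mu.
\end{align*}
In particular, every point of $X$ lies on a systolic loop.
\end{thm}

We do not prove that extremal spaces are manifolds, nor that their tangent norms are Euclidean.

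Several of our methods come from earlier work. The description of covers by chains is due to Berestovskii, Plaut and Wilkins \cite{BP,PW}, and its use for intrinsic flat limits was suggested in \cite{SS}. The volume estimate for balls and the counting of nerves follow Gromov's treatment of regular cycles \cite[6.4]{G}. The semicontinuity of the inscribed Riemannian volume is due to Ivanov \cite{Iv}. Song applied Wenger's theorem to cycles representing a group homology class in his work on the spherical Plateau problem \cite{So}.

Section~\ref{sec-back} reviews currents, volume and systolic volume. Section~\ref{sec-chains} develops covers of metric spaces and their homology classes. The theorems are proven in Sections~\ref{sec-cover}--\ref{sec-equi}. The last two sections contain examples and open questions.

\section{Background}\label{sec-back}

Here we state the results that we will apply. Open and closed balls are denoted $B(x,t)$ and $\bar B(x,t)$, and $N_t(A)$ is the open $t$-neighborhood of $A$.

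\subsection{Integral Currents and Intrinsic Flat Convergence}

We use the integral currents of Ambrosio and Kirchheim \cite{AK}, with mass measure $\|T\|$ and mass $\mass(T)$. A \emph{cycle} is an integral current with $\partial T=0$. In an integral current space $(X,d,T)$, the set $X$ consists of the points where $\|T\|$ has positive lower density, and its completion $\bar X$ is $\spt T$ \cite{SW}.

If $\rho$ is $1$-Lipschitz, then for almost every $t$ the current $T\rstr\{\rho\le t\}$ is integral, and the slice $\langle T,\rho,t\rangle=\partial(T\rstr\{\rho\le t\})-(\partial T)\rstr\{\rho\le t\}$ satisfies
\begin{equation}\label{eq-slice}
\mass(\langle T,\rho,t\rangle)\le\frac{d}{dt}\|T\|(\{\rho\le t\})
\end{equation}
\cite[Section 5]{AK}. The flat norm $\Fl(S)$ is the infimum of $\mass(U)+\mass(V)$ over integral currents with $S=U+\partial V$.

\begin{thm}[\cite{SW,W2}]\label{thm-wenger}
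If $(X_j,d_j,T_j)\Fto(X,d,T)$, then all these spaces can be embedded isometrically in $\ell^\infty$ so that $\Fl(T_j-T)\to0$. If $T_j$ are $n$-cycles in compact spaces $X_j$, with bounded masses and diameters, then a subsequence of the $X_j$ can be embedded isometrically in $\ell^\infty$ so that $\Fl(T_j-T)\to0$ for some $n$-cycle $T$. In both cases $T_j\to T$ weakly, and every point of $\spt T$ is a limit of points of $\spt T_j$.
\end{thm}

\begin{thm}[{\cite{W1}, \cite[Section 3]{W2}}]\label{thm-fill}
For $k\ge1$ there is a constant $\gamma_k$ such that every $k$-cycle $S$ in $\ell^\infty$ bounds an integral current $V$ with $\mass(V)\le\gamma_k\mass(S)^{(k+1)/k}$ and
\[
\|V\|(\bar B(x,t))\ge t^{k+1}/\gamma_k\qquad\text{for }x\in\spt V,\ t\le d(x,\spt S).
\]
\end{thm}

It follows that $\spt V$ lies within distance $C_k\mass(S)^{1/k}$ of $\spt S$, and that $\spt V$ is compact if $\spt S$ is. We also need two classical facts in Euclidean space.

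\begin{thm}[{\cite[4.2 and 4.4]{F}}]\label{thm-ff}
\emph{(i)} The homology of the integral currents in a finite polyhedron is its singular homology. Only finitely many classes contain a cycle of mass below a given bound.

\emph{(ii)} Let $T$ be an $n$-cycle with compact support in an open set $U\subset\R^m$. There are integral polyhedral cycles $Q_k$, homologous to $T$ in $U$, such that $Q_k\to T$ weakly and the Euclidean masses converge.
\end{thm}

In (ii), the approximation theorem \cite[4.2.20--21]{F} gives polyhedral chains whose boundaries have small mass, and the deformation theorem closes them up with polyhedral chains of small mass.

\subsection{The Inscribed Riemannian Volume}

An integral $n$-current $T$ is concentrated on countably many disjoint compact sets $K_\alpha$ with bi-Lipschitz charts $u_\alpha:K_\alpha\to\R^n$. In these charts,
\[
T(\phi,F_1,\dots,F_n)=\sum_\alpha\int\theta\,\phi\,\det dF
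\]
with an integer multiplicity $\theta$ \cite[Section 4]{AK}. At almost every point $x$ the metric has a differential, which is a norm $\|\cdot\|_x$ \cite{K}. Let $g_x$ be the inner product whose unit ball is the ellipsoid of largest volume inside the unit ball of $\|\cdot\|_x$. The \emph{volume measure} of $T$ and its \emph{volume} are
\[
\mu_T=|\theta|\,d\!\vol_g,\qquad \vol(T)=\mu_T(\spt T).
\]
By \cite[Lemma 4]{K} and the continuity of the John ellipsoid, for each $\eps>0$ the charts can be chosen so that:
\begin{equation}\label{eq-charts}
\parbox{0.85\textwidth}{$u_\alpha$ is $(1+\eps)$-bi-Lipschitz into a normed space $(\R^n,\|\cdot\|_\alpha)$ whose John ellipsoid is the standard ball, and $g_x$ is within a factor $(1+\eps)^2$ of the standard inner product for almost every $x\in K_\alpha$.}
\end{equation}

The following lemma is essentially due to Ivanov \cite{Iv}. We include the proof for currents.

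\begin{lem}\label{lem-vol}
We have $\|T\|\le\mu_T\le n^{n/2}\|T\|$. Volume is subadditive and does not increase under $1$-Lipschitz maps. If $T_j\to T$ weakly and $O$ is open, then $\mu_T(O)\le\liminf\mu_{T_j}(O)$.
\end{lem}

\begin{proof}
Call a map $F$ into $\R^n$ admissible if $F=A\circ(f_1,\dots,f_m)$, where $\sum\Lip(f_i)^2\le n$ and $A:\R^m\to\R^n$ is linear of Euclidean operator norm at most $1$. We claim that $\mu_T$ is the least measure with $|T(\phi,F)|\le\int|\phi|\,d\mu_T$ for all admissible $F$.

Since $\|v\|_x\le|v|_g$, we have $|df_i|_g\le\Lip(f_i)$. So $\sum_k|dF_k|_g^2\le n$, and the Jacobian of $F$ with respect to $g$ is at most $1$. Thus $\mu_T$ has the stated property.

Conversely, take a chart as in (\ref{eq-charts}). By John's theorem \cite{J}, there are unit vectors $e_i$ with $|\langle e_i,v\rangle|\le\|v\|_\alpha$ and weights $w_i>0$ with $\sum w_i\,e_i\otimes e_i=I$. In particular $\sum w_i=n$. Extend $(1+\eps)^{-1}\sqrt{w_i}\langle e_i,u_\alpha\rangle$ to a $\sqrt{w_i}$-Lipschitz function $f_i$, and let $A$ have columns $\sqrt{w_i}\,e_i$. Then $F$ is admissible and equals $(1+\eps)^{-1}u_\alpha$ on $K_\alpha$. So any measure with the stated property is at least $(1+\eps)^{-2n}\mu_T$ on $K_\alpha$. This proves the claim.

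Any $n$ functions with Lipschitz constant $1$ form an admissible map, and the components of an admissible map are $\sqrt n$-Lipschitz. This gives the comparison with $\|T\|$. The second assertion is immediate from the claim. As in \cite[Proposition 2.7]{AK}, $\mu_T(O)$ is the supremum of the finite sums $\sum_\beta T(\phi_\beta,F^\beta)$ with $F^\beta$ admissible, $\phi_\beta$ Lipschitz and $\sum|\phi_\beta|\le1_O$. Each such sum is weakly continuous in $T$.
\end{proof}

\subsection{Systolic Volume}

A \emph{Riemannian cycle} representing $a\in H_n(G)$ is a closed oriented $n$-dimensional pseudomanifold $P$ with a piecewise smooth Riemannian metric and a map $f:P\to BG$ such that $f_*[P]=a$. Its systole is the least length of a loop whose image in $BG$ is not contractible. One defines
\[
\sigma(G,a)=\inf\vol(P)/\sys(P)^n.
\]
We allow $P$ to be disconnected. This does not affect the infimum, because its pieces can be joined by long thin tubes. For a homomorphism $\varphi:\Gamma\to G$, the definition gives
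\begin{equation}\label{eq-monotone}
\sigma(G,\varphi_*b)\le\sigma(\Gamma,b).
\end{equation}

\begin{thm}\label{thm-sigma}
\emph{(i) \cite[Section 6]{G}} If $a\ne0$ then $\sigma(G,a)>0$.

\emph{(ii) \cite{Ba,Br}, \cite[Proposition 2.4]{BB}} If $M$ is a closed connected oriented manifold of dimension $n\ge3$, then $\sigma(M)=\sigma(\pi_1M,[M])$.
\end{thm}

\section{Covers Defined by Chains}\label{sec-chains}

In this section we describe covers in a way that does not require paths, and we attach to them a homology class which is stable in the flat norm.

\subsection{Holonomies}

An \emph{$r$-chain} in a metric space is a sequence $x_0,\dots,x_k$ with $d(x_{i-1},x_i)<r$. Its length is $\sum d(x_{i-1},x_i)$.

\begin{defn}
A \emph{$G$-holonomy of scale $r$} on $X$ assigns an element $c(x,y)\in G$ to each pair with $d(x,y)<r$, so that $c(x,y)c(y,z)=c(x,z)$ whenever the three mutual distances are less than $r$. The \emph{product} of an $r$-chain is $c(x_0,x_1)\cdots c(x_{k-1},x_k)$. The \emph{systole} $\sys(c)$ is the infimum of the lengths of the closed $r$-chains with nontrivial product. Two holonomies are \emph{equivalent} if $c'(x,y)=h(x)c(x,y)h(y)^{-1}$ for some function $h:X\to G$.
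\end{defn}

Equivalent holonomies have the same systole. Gluing the sets $B(x,r/2)\times G$ with the transition functions $c(x,y)$ gives a principal $G$-covering of $X$. By a \emph{$G$-cover} we mean a covering given by a holonomy in this way.

Suppose $X$ is geodesic. Then $c(x,y)$ is the monodromy along a shortest path from $x$ to $y$, once a point has been chosen in each fiber. Hence $\sys(c)$ is the infimum of the lengths of the loops that lift to open paths. Conversely, if a principal $G$-covering of $X$ has systole at least $s>0$, the same rule defines a holonomy of scale $s/3$. So for geodesic spaces we recover the usual notions.

If two consecutive steps of an $r$-chain have total length less than $r$, we may delete the point between them. This keeps the product and does not increase the length. Therefore:
\begin{equation}\label{eq-short}
\parbox{0.85\textwidth}{every closed $r$-chain of length less than $s$ can be reduced to one with the same product, no greater length, and fewer than $2s/r+1$ steps.}
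\end{equation}

For any map $p$ into $X$, continuous or not, we write $p^*c(y,y')=c(py,py')$.

\begin{lem}\label{lem-pull}
Let $c$ be a holonomy of scale $r$ on $X$, and let $r'+2\eps\le r$. Suppose $p:Y\to X$ satisfies $d(py,py')\le d(y,y')+\eps$ for all $y,y'$. Then $p^*c$ is a holonomy of scale $r'$. If $\sys(c)\ge s$, then
\[
\sys(p^*c)\ge s-(2s/r'+1)\eps.
\]
If $q$ is another such map and $d(py,qy)\le\eps$ for all $y$, then $p^*c$ and $q^*c$ are equivalent.
\end{lem}

\begin{proof}
The first assertion is clear. For the second, reduce a closed $r'$-chain by (\ref{eq-short}) and note that $p$ lengthens each step by at most $\eps$. For the third, take $h(y)=c(py,qy)$. If $d(y,y')<r'$, the four points $py,py',qy,qy'$ have mutual distances less than $r$, so $c(py,py')=h(y)c(qy,qy')h(y')^{-1}$.
\end{proof}

\subsection{The Class of a Cycle}

Let $A$ be a subset of a complete metric space $Z$, and let $c$ be a holonomy of scale $r$ on $A$. For finite $F\subset A$, let $R(F)\subset\R^F$ be the complex whose simplices are the subsets of diameter less than $r$. The holonomy defines a flat $G$-bundle on $R(F)$, hence a classifying map $R(F)\to BG$. Up to homotopy this map depends only on the equivalence class of $c$, and it is compatible with enlarging $F$.

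We say that an integral current $T$ in $Z$ is \emph{carried by $A$} if $\spt T\subset N_\rho(F)$ for some finite $F\subset A$ and some $\rho<r/2$. Normalizing the functions $(r/2-d(\cdot,x))_+$ for $x\in F$ then gives a Lipschitz map $\psi:\spt T\to R(F)$ such that
\begin{equation}\label{eq-psi}
\text{the coordinate $\psi_x$ vanishes outside $B(x,r/2)$, for each $x\in F$.}
\end{equation}
If $T$ is an $n$-cycle, its \emph{class} $c_*[T]\in H_n(G)$ is the image of $[\psi_\#T]\in H_n(R(F))$. Two Lipschitz maps satisfying (\ref{eq-psi}), for sets $F$ and $F'$, are joined by a straight line homotopy in $R(F\cup F')$. So any such map may be used to compute the class.

The class is additive. It vanishes if $T=\partial V$ with $V$ carried by $A$. It also vanishes if $T$ is carried by a subset on which $c$ is equivalent to the trivial holonomy. For a Riemannian cycle $(P,f)$, with the holonomy of the covering classified by $f$, the composition $P\to R(F)\to BG$ classifies the same covering. Thus $c_*[P]=f_*[P]$.

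\begin{lem}\label{lem-natural}
Let $\Phi:Z'\to Z$ be $1$-Lipschitz and $A'\subset Z'$. Suppose $p:A'\to A$ satisfies $d(px,\Phi x)\le\eps$, and let $r'+2\eps\le r$. Give $p^*c$ the scale $r'$. If a cycle $T$ is carried by $A'$, then $\Phi_\#T$ is carried by $A$ and
\[
(p^*c)_*[T]=c_*[\Phi_\#T].
\]
\end{lem}

\begin{proof}
We have $\Phi(B(x,t))\subset B(px,t+\eps)$, which gives the first assertion. Let $\psi'$ and $\psi$ be maps as in (\ref{eq-psi}) for $T$ and $\Phi_\#T$. The map $p$ induces a simplicial map of the complexes which respects the bundles. At a point $z\in\spt T$, both $p\psi'(z)$ and $\psi\Phi(z)$ are convex combinations of vertices in $B(\Phi z,r/2)$. So the two maps are joined by a straight line homotopy. (We may take $F$ large enough that $\psi$ is defined on $\Phi(\spt T)$.)
\end{proof}

In particular, the class does not change when the scale is decreased. The next lemma shows that it is locally constant in the flat norm, uniformly in $A$ and $G$.

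\begin{lem}\label{lem-stable}
There is $\kappa=\kappa(n)>0$ with the following property. Let $A\subset\ell^\infty$ be compact, with a holonomy $c$ of scale $1/3$. If $S$ is an $n$-cycle supported in $N_{1/20}(A)$ and $\Fl(S)<\kappa$, then $c_*[S]=0$.
\end{lem}

\begin{proof}
Write $S=U+\partial V$ with $\mass(U)+\mass(V)<\kappa$, and let $\rho=d(\cdot,A)$. By (\ref{eq-slice}), there is $t\in(1/20,1/10)$ such that $V_t=V\rstr\{\rho\le t\}$ is integral and $\mass(\langle V,\rho,t\rangle)\le20\kappa$. Then
\[
S-\partial V_t=U\rstr\{\rho\le t\}-\langle V,\rho,t\rangle
\]
is a cycle of mass at most $21\kappa$ supported in $\{\rho\le1/10\}$. If $\kappa$ is small, Theorem~\ref{thm-fill} gives a filling $V'$ of it supported in $\{\rho\le3/20\}$. Since $3/20<1/6$ and $A$ is compact, $V_t+V'$ is carried by $A$. Its boundary is $S$.
\end{proof}

\subsection{Comparison with Riemannian Cycles}

A \emph{$G$-cycle} is a triple $(X,T,c)$, where $X$ is a compact metric space, $T$ is an $n$-cycle in $X$, and $c$ is a $G$-holonomy on $X$. It \emph{represents} the class $c_*[T]$. Admitting these objects does not lower the systolic volume:

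\begin{prop}\label{prop-relax}
If $(X,T,c)$ represents $a$ and $\sys(c)\ge s>0$, then
\[
\vol(T)\ge\sigma(G,a)\,s^n.
\]
\end{prop}

\begin{proof}
Let $r$ be the scale of $c$, and let $\eps>0$ be small. Let $\Phi:X\to\R^m$ be given by the distances to the points of a finite $\eps/2$-net. With the maximum norm on $\R^m$, the map $\Phi$ is $1$-Lipschitz and $d(x,y)\le\|\Phi x-\Phi y\|_\infty+\eps$.

Put $U=N_\eps(\Phi X)$, and choose $p:U\to X$ with $\|\Phi pu-u\|_\infty<\eps$. Then
\[
d(pu,pu')\le\|u-u'\|_\infty+3\eps,\qquad d(p\Phi x,x)\le2\eps.
\]
By Lemma~\ref{lem-pull}, $c'=p^*c$ is a holonomy of scale $r/2$ on $U$ with systole at least $s_\eps=s-3(4s/r+1)\eps$. Two applications of Lemma~\ref{lem-natural} give
\[
c'_*[\Phi_\#T]=((p\Phi)^*c)_*[T]=a.
\]

Approximate $\Phi_\#T$ by polyhedral cycles as in Theorem~\ref{thm-ff}(ii). In $(\R^m,\|\cdot\|_\infty)$, the density of $\vol$ with respect to Euclidean mass is a continuous function of the tangent plane. By Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP}, the volumes of the approximations converge. So there is a polyhedral cycle $Q$ in $U$ with $c'_*[Q]=a$ and $\vol(Q)\le\vol(T)+\eps$.

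Triangulate $Q$, take each simplex as many times as its multiplicity, and glue the $(n-1)$-faces in cancelling pairs. After subdivision this gives an oriented pseudomanifold $P$ and a piecewise affine map $\iota:P\to U$ with $\iota_\#[P]=Q$. On each simplex of $Q$, both the John inner product and the Euclidean inner product dominate $\|\cdot\|_\infty^2$. Use the Euclidean one near the boundary of the simplex, the John one outside a slightly larger neighborhood of the boundary, and a convex combination in between. For thin enough neighborhoods we obtain a piecewise smooth metric on $P$ with $\vol(P)\le\vol(Q)+\eps$, for which $\iota$ does not increase lengths.

With the covering defined by $\iota^*c'$ on each component, $P$ is a Riemannian cycle representing $a$ with systole at least $s_\eps$. Hence $\sigma(G,a)s_\eps^n\le\vol(T)+2\eps$. Let $\eps\to0$.
\end{proof}

\begin{defn}\label{def-extremal}
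A $G$-cycle $(X,T,c)$ representing $a\ne0$ is \emph{extremal} if $X=\spt T$, $\sys(c)\ge1$ and $\vol(T)=\sigma(G,a)$.
\end{defn}

By Proposition~\ref{prop-relax} and Theorem~\ref{thm-sigma}(i), an extremal cycle has systole exactly $1$.

\section{Proof of Theorem~\ref{thm-cover}}\label{sec-cover}

We first construct the group $\Gamma$. Let $X$ be a compact metric space. Fix a finite set $F\subset X$ and a map $p:X\to F$ which fixes $F$ and moves each point by at most $1/100$. Let $\mathcal W$ be the finite set of all sequences $(px_0,\dots,px_k)$, where $x_0,\dots,x_k$ is a closed $1/4$-chain in $X$ of length less than $1$ with $k\le8$.

Let $\Gamma$ be the group with a generator $e_{vw}$ for each pair $(v,w)=(px,py)$ with $d(x,y)<1/4$, and a relation
\[
e_{w_0w_1}\cdots e_{w_{k-1}w_k}=1\qquad\text{for each }(w_0,\dots,w_k)\in\mathcal W.
\]
Put $e(x,y)=e_{px,py}$. A closed $1/4$-chain with at most three steps has length less than $1$, so $e$ is a $\Gamma$-holonomy of scale $1/4$. By (\ref{eq-short}), $\sys(e)\ge1$. We call $(\Gamma,e)$ the \emph{standard holonomy} of $X$. For geodesic $X$ it plays the role of the $\delta$-cover of \cite{SWei1} with $\delta=1/2$.

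We will need Theorem~\ref{thm-cover} in the following generality.

\begin{thm}\label{thm-transfer}
Let $(X_j,T_j,c_j)$ be $G_j$-cycles in $\ell^\infty$ representing classes $a_j$, where $c_j$ has scale $1/3$ and $\sys(c_j)\ge1$. Suppose $\Fl(T_j-T)\to0$ and $X=\spt T$ is compact. If $T=0$, then $a_j=0$ for all large $j$. Otherwise let $(\Gamma,e)$ be the standard holonomy of $X$. Then for all large $j$ there is a homomorphism $\varphi_j:\Gamma\to G_j$ with $\varphi_{j*}e_*[T]=a_j$.
\end{thm}

\begin{proof}
If $T=0$, apply Lemma~\ref{lem-stable} to $T_j$. So assume $T\ne0$. Every point of $X$ is a limit of points of $X_j$, and $X$ is compact. Hence there are maps $q_j:X\to X_j$ which move each point by at most $\eps_j$, where $\eps_j\to0$. Below, $j$ is large and all holonomies on $X$ have scale $1/4$.

\vspace{.1cm}
We claim: \emph{$(q_j^*c_j)_*[T]=a_j$ and $\sys(q_j^*c_j)\ge1-18\eps_j$.}

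\vspace{.1cm}
The bound on the systole is Lemma~\ref{lem-pull} with $\eps=2\eps_j$. By Lemma~\ref{lem-natural}, $(q_j^*c_j)_*[T]=c_{j*}[T]$. The cycle $T-T_j$ is supported in $N_{1/20}(X_j)$ and has flat norm less than $\kappa$. So $c_{j*}[T]=c_{j*}[T_j]=a_j$ by Lemma~\ref{lem-stable}.

\vspace{.1cm}
Our second claim: \emph{the rule $e_{vw}\mapsto c_j(q_jv,q_jw)$ defines a homomorphism $\varphi_j:\Gamma\to G_j$.}

\vspace{.1cm}
By Lemma~\ref{lem-pull} with $\eps=1/50+2\eps_j$, the holonomy $(q_jp)^*c_j$ is defined and is equivalent to $q_j^*c_j$. So its systole is at least $1-18\eps_j$. For each word in $\mathcal W$, fix one closed chain of length less than $1$ which gives rise to it. There are finitely many words, so these chains all have length at most some $L<1$. Once $1-18\eps_j>L$, each of them has trivial product under $(q_jp)^*c_j$. This says that the relations of $\Gamma$ are satisfied, and the claim follows.

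By construction $\varphi_j\circ e=(q_jp)^*c_j$, which is equivalent to $q_j^*c_j$. The first claim now gives $\varphi_{j*}e_*[T]=a_j$.
\end{proof}

Note that $\varphi_j\circ e$ is a $G_j$-holonomy on $X$ with systole at least $1$ and class $a_j$. So Proposition~\ref{prop-relax} gives
\begin{equation}\label{eq-upper}
\sigma(G_j,a_j)\le\vol(T)\qquad\text{for all large }j.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-cover}]
The universal cover of $M_j$ is given by a holonomy of scale $1/3$, systole at least $1$ and class $[M_j]$. Apply Theorems~\ref{thm-wenger} and~\ref{thm-transfer}. If $M_\infty$ is a closed Riemannian manifold, the covering defined by $\varphi_j\circ e$ is classified by a map $M_\infty\to B\pi_1(M_j)$ sending the fundamental class to $[M_j]$. When $M_j$ is aspherical, this is a map to $M_j$ of degree one.
\end{proof}

\section{Proofs of Theorems~\ref{thm-exist} and~\ref{thm-minseq}}

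\subsection{Volumes of Balls}

A ball of too little volume can be replaced by a smaller filling. Following Gromov, we attach the filling abstractly, so that the systole is not decreased at all.

\begin{lem}\label{lem-density}
There is $\lambda_n>0$ with the following property. Let $(X,T,c)$ represent $a$, where $c$ has scale $r$ and $\sys(c)\ge1$. Put $\eta=\vol(T)-\sigma(G,a)$. If $x\in X$, $0<t_0<t_1\le r/4$ and $\mu_T(\bar B(x,t_0))>\eta$, then
\[
\mu_T(\bar B(x,t_1))\ge\lambda_n(t_1-t_0)^n.
\]
\end{lem}

\begin{proof}
Let $v(t)=\mu_T(\bar B(x,t))$. By (\ref{eq-slice}) and $\|T\|\le\mu_T$, for almost every $t\in(t_0,t_1)$ the ball $B=\bar B(x,t)$ gives a cycle $S=\partial(T\rstr B)$ with $\mass(S)\le v'(t)$. Fix such a $t$.

Embed $B$ in $\ell^\infty$, and let $V$ be the filling of $S$ from Theorem~\ref{thm-fill}. Glue the compact set $W=B\cup\spt V$ to $X$ along $B$. The result is a compact space $X'$ containing $X$ and $W$ isometrically, in which
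\[
d(y,w)=\min_{z\in B}\big(d(y,z)+d(z,w)\big)\qquad\text{for }y\in X,\ w\in W.
\]
Let $p:X'\to X$ be the identity on $X$ and send $W\setminus B$ to $x$. It increases distances by at most $t$, so $c'=p^*c$ is a holonomy of scale $r/2$.

\vspace{.1cm}
We claim: \emph{$\sys(c')\ge1$, and $T'=T-T\rstr B+V$ has class $a$.}

\vspace{.1cm}
On $W$ we have $c'(w,w')=c(x,pw)^{-1}c(x,pw')$, so $c'$ is equivalent there to the trivial holonomy. Hence the cycle $T\rstr B-V$ has class zero, and $c'_*[T']=c'_*[T]=a$. Also, closed chains in $W$ have trivial product.

Take any other closed $r/2$-chain in $X'$. Consider a maximal run $w_1,\dots,w_k$ of points in $W\setminus B$, lying between points $y,y'\in X$. Choose $z,z'\in B$ realizing the minima for $d(y,w_1)$ and $d(y',w_k)$. The $r$-chain $y,z,z',y'$ is no longer than $y,w_1,\dots,w_k,y'$. It has the same product, because
\[
c(y,x)c(x,y')=c(y,z)c(z,x)c(x,z')c(z',y')=c(y,z)c(z,z')c(z',y').
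\]
Replacing all such runs gives a closed $r$-chain in $X$ with the same product and no greater length. This proves the claim.

By Proposition~\ref{prop-relax} and Lemma~\ref{lem-vol},
\[
\sigma(G,a)\le\vol(T')\le\vol(T)-v(t)+n^{n/2}\gamma_{n-1}v'(t)^{n/(n-1)}.
\]
So the positive nondecreasing function $v-\eta$ satisfies $v-\eta\le C_n(v')^{n/(n-1)}$ almost everywhere on $(t_0,t_1)$. Thus the derivative of $(v-\eta)^{1/n}$ is bounded below by a positive dimensional constant. Integrating, and using $\eta\ge0$, gives the lemma.
\end{proof}

For an extremal cycle $\eta=0$. Letting $t_0\to0$, we obtain
\begin{equation}\label{eq-ahlfors}
\mu_T(B(x,t))\ge\lambda_nt^n\qquad\text{for all }x\in X,\ t\le r/4.
\end{equation}
So every point has positive lower density, and $(X,d,T)$ is an integral current space.

\subsection{Limits of Minimizing Sequences}

\begin{prop}\label{prop-compact}
Let $(X_j,T_j,c_j)$ be $G_j$-cycles of bounded diameter representing classes $a_j\ne0$, where $c_j$ has scale $1/3$ and $\sys(c_j)\ge1$. Suppose $\sigma(G_j,a_j)=\sigma$ for all $j$, and $\vol(T_j)\to\sigma$. Then a subsequence embeds in $\ell^\infty$ so that $\Fl(T_j-T)\to0$, where:
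\begin{enumerate}
\item $X=\spt T$ is compact, and for all large $j$ it has a holonomy of scale $1/4$ which makes it extremal for $(G_j,a_j)$;
\item $\mu_{T_j}\to\mu_T$ weakly;
\item if the $(X_j,T_j,c_j)$ are extremal, then $X_j\to X$ in the Hausdorff distance.
\end{enumerate}
\end{prop}

\begin{proof}
Theorem~\ref{thm-wenger} gives a subsequence and a limit $T$. Let $x\in X$ and $0<t\le1/12$, and choose $x_j\in X_j$ with $x_j\to x$. By Lemma~\ref{lem-vol},
\[
\liminf_j\mu_{T_j}(\bar B(x_j,t/2))\ge\mu_T(B(x,t/4))>0,
\]
while $\vol(T_j)-\sigma\to0$. So Lemma~\ref{lem-density} gives $\mu_{T_j}(\bar B(x_j,t))\ge\lambda_n(t/2)^n$ for large $j$. It follows that a $3t$-separated subset of $X$ has at most $\sigma\lambda_n^{-1}(2/t)^n$ points. Hence $X$ is compact.

Now Theorem~\ref{thm-transfer} applies. It shows that $T\ne0$, and it provides the holonomies $\varphi_j\circ e$. We have $\vol(T)\ge\sigma$ by (\ref{eq-upper}) and $\vol(T)\le\sigma$ by semicontinuity. This proves (1). Semicontinuity on open sets and convergence of the total volumes give (2).

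For (3), we already know that $X$ lies in arbitrarily small neighborhoods of $X_j$. Suppose that along a subsequence some $x_j\in X_j$ satisfy $d(x_j,X)\ge2t$, where $0<t\le1/12$. By (\ref{eq-ahlfors}), $\mu_{T_j}$ gives measure at least $\lambda_nt^n$ to the complement of $N_t(X)$. This contradicts (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-minseq}]
Truncating the distance at $D\ge1$ does not affect the volume, the holonomy of scale $1/3$, its systole or its class. By Theorem~\ref{thm-sigma}(ii), Proposition~\ref{prop-compact} applies with $(G_j,a_j)=(\pi_1M,[M])$.
\end{proof}

\subsection{A Geodesic Extremal Space}

\begin{proof}[Proof of Theorem~\ref{thm-exist}]
Take Riemannian cycles representing $a$, with systole $1$ and volumes tending to $\sigma=\sigma(G,a)$. Truncate their distances at $1$. Proposition~\ref{prop-compact} gives an extremal cycle $(X,T,c)$ of scale $1/4$ and diameter at most $1$. It need not be geodesic, so we take a second limit.

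For $k\ge4$, let $d_k(x,y)$ be the infimum of the lengths of the $1/k$-chains from $x$ to $y$, truncated at $1$. Then $d\le d_k\le kd$, and $d_k=d$ on pairs with $d<1/k$. So $T$ is a cycle in the compact space $(X,d_k)$, with the same volume.

When $d_k(x,y)<1/3$, let $c_k(x,y)$ be the product of any $1/k$-chain from $x$ to $y$ of length less than $1/3$. This is well defined because $\sys(c)\ge1$. A closed $1/3$-chain for $d_k$ of length less than $1$ refines to a closed $1/k$-chain for $d$ of length less than $1$. Hence $c_k$ is a holonomy of scale $1/3$ with systole at least $1$. It agrees with $c$ at scale $1/k$, so its class is $a$ by Lemma~\ref{lem-natural}. Thus every $(X,d_k)$ is extremal.

By Proposition~\ref{prop-compact}, a subsequence converges in the Hausdorff sense to an extremal space $Y$. Two points with $d_k<1$ have a midpoint up to an error $2/k$. So any two points of $Y$ at distance less than $1$ have a midpoint, and are therefore joined by a geodesic. It follows that $Y$ has finitely many path components, at mutual distance $1$. With its induced length metric, each is a compact geodesic space, and distances less than $1$ are unchanged.

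Join these components at one point, and identify the fibers of their $G$-covers over that point equivariantly. A loop in the wedge lifts to a closed path if all of its excursions into the components do, so the systole is at least $1$. Volumes and classes add. The wedge is therefore a geodesic extremal space for $(G,a)$. Its cover is given by a holonomy of scale $1/3$, so (\ref{eq-ahlfors}) holds for $t\le1/12$.
\end{proof}

\section{Proof of Theorem~\ref{thm-discrete}}

\begin{proof}
Suppose $a\ne0$ and $\sigma(G,a)\le V$. Let $(X,T,c)$ be a geodesic extremal space for $(G,a)$, with $c$ of scale $1/3$. Let $F$ be a maximal $1/100$-separated subset of $X$, and let $p:X\to F$ be a nearest point map. By (\ref{eq-ahlfors}), $F$ has at most $N=200^nV/\lambda_n$ points. Let $(\Gamma,e)$ be the standard holonomy built from $F$ and $p$, and put $b=e_*[T]$.

\vspace{.1cm}
We claim: \emph{there is a homomorphism $\Gamma\to G$ sending $b$ to $a$, and $\sigma(\Gamma,b)=\sigma(G,a)$.}

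\vspace{.1cm}
By Lemma~\ref{lem-pull}, $p^*c$ is equivalent to $c$ at scale $1/4$. So it has class $a$ and systole at least $1$. Hence $e_{vw}\mapsto c(v,w)$ respects the relations of $\Gamma$ and defines a homomorphism $\varphi$ with $\varphi\circ e=p^*c$. Thus $\varphi_*b=a$. By (\ref{eq-monotone}) and Proposition~\ref{prop-relax} applied to $(X,T,e)$,
\[
\sigma(G,a)\le\sigma(\Gamma,b)\le\vol(T)=\sigma(G,a).
\]

\vspace{.1cm}
Our second claim: \emph{up to isomorphism, only finitely many pairs $(\Gamma,b)$ arise.}

\vspace{.1cm}
Number the points of $F$. The presentation of $\Gamma$ is determined by a set of pairs and a set of sequences of at most nine terms, in an alphabet of at most $N$ letters. The complex $R(F)$, formed at scale $1/4$, has at most $N$ vertices. So there are finitely many possibilities for $\Gamma$ and $R(F)$. They determine the homomorphism $H_n(R(F))\to H_n(\Gamma)$.

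The class $b$ is the image of $[\psi_\#T]$, where $\psi$ is obtained by normalizing the functions $(1/8-d(\cdot,x))_+$ for $x\in F$. The sum of these functions is at least $1/8-1/100$, so $\Lip(\psi)$ is bounded in terms of $N$. Therefore $\mass(\psi_\#T)$ is bounded in terms of $n$ and $V$. By Theorem~\ref{thm-ff}(i), there are finitely many possibilities for its homology class. This proves the second claim, and with it the first part of the theorem.

Now take a sequence of geodesic extremal spaces of volume at most $V$, with holonomies of scale $1/3$. By the first part, we may pass to a subsequence on which the volume is constant. Placing disjoint balls along a geodesic and using (\ref{eq-ahlfors}) bounds the diameters. By Proposition~\ref{prop-compact}, a further subsequence converges in both senses to an extremal space. This space is geodesic, being a compact Gromov--Hausdorff limit of geodesic spaces.
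\end{proof}

Corollary~\ref{cor-discrete} follows from Theorem~\ref{thm-discrete} and Theorem~\ref{thm-sigma}.

\section{Proof of Theorem~\ref{thm-equi}}\label{sec-equi}

\begin{proof}
Let $(X,T,c)$ be a geodesic extremal space for $(G,a)$, and let $\mathcal S$ be its set of systolic loops. Since the systole is $1$, this is the set of all $1$-Lipschitz maps $\R/\Z\to X$ which lift to open paths. Uniformly close loops lift in the same way. So by the Arzel\`a--Ascoli theorem, $\mathcal S$ is compact and nonempty. For a Lipschitz map $F:X\to\R^k$, put
\[
E_F(\gamma)=\int_0^1|(F\circ\gamma)'|^2\,dt,\qquad D_F=\frac1{n\sigma}\int_X\sum_i|dF_i|_g^2\,d\mu.
\]
The function $E_F$ is bounded and lower semicontinuous on $\mathcal S$. We proceed in four steps.

\vspace{.1cm}
We claim: \emph{for every $F$ there is $\gamma\in\mathcal S$ with $E_F(\gamma)\le D_F$.}

\vspace{.1cm}
For small $\eps>0$, consider the metric
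\[
d_\eps(x,y)=\big(d(x,y)^2+\eps|F(x)-F(y)|^2\big)^{1/2}.
\]
All error terms below have constants independent of $\eps$. The square of the tangent norm of $d_\eps$ is $\|v\|_x^2+\eps|dF(v)|^2$, which is at most $|v|_g^2+\eps|dF(v)|^2$. Its unit ball therefore contains the unit ball of the latter inner product. So the volume of $T$ in $(X,d_\eps)$ is at most $\sigma(1+n\eps D_F/2)+O(\eps^2)$.

Restrict $c$ to the pairs with $d_\eps<\eps$. By Lemma~\ref{lem-natural} the class is still $a$. By Proposition~\ref{prop-relax}, there is a closed chain $x_0,\dots,x_l$ with nontrivial product, with steps less than $\eps$, and with
\[
\sum_id_\eps(x_{i-1},x_i)\le1+\eps D_F/2+O(\eps^2).
\]
We may assume $\ell_i=d(x_{i-1},x_i)>0$. Put $\Delta_i=F(x_i)-F(x_{i-1})$. We have $\sum\ell_i\ge1$ because $\sys(c)=1$, and
\[
d_\eps(x_{i-1},x_i)=\ell_i+\frac\eps2\frac{|\Delta_i|^2}{\ell_i}+O(\eps^2\ell_i).
\]
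Hence $\sum\ell_i=1+O(\eps)$ and $\sum|\Delta_i|^2/\ell_i\le D_F+O(\eps)$.

Join consecutive points by geodesics, and parametrize the resulting loop on $\R/\Z$ with constant speed. It lifts to an open path. As $\eps\to0$, a subsequence of these loops converges uniformly to some $\gamma\in\mathcal S$. The piecewise linear interpolations of the values $F(x_i)$ converge uniformly to $F\circ\gamma$. Their energies are $(\sum\ell_i)\sum|\Delta_i|^2/\ell_i\le D_F+O(\eps)$. The claim follows from the lower semicontinuity of energy.

\vspace{.1cm}
Our second claim: \emph{there is a probability measure $m$ on $\mathcal S$ with $\int E_f\,dm\le D_f$ for every Lipschitz function $f$.}

\vspace{.1cm}
Each inequality defines a closed subset of the compact space of probability measures on $\mathcal S$. So it suffices to treat finitely many functions $f_1,\dots,f_k$. Let $C$ be the set of $y\in\R^k$ for which some $m$ satisfies $y_i\ge\int E_{f_i}\,dm$ for all $i$. This set is closed, convex and invariant under increasing any coordinate. If $(D_{f_i})_i\notin C$, a separating hyperplane gives numbers $t_i\ge0$ with
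\[
\sum t_iD_{f_i}<\min_{\mathcal S}\sum t_iE_{f_i}.
\]
This contradicts the first claim for $F=(\sqrt{t_i}f_i)_i$.

\vspace{.1cm}
Define measures on $X$ by
\[
\nu(B)=\int\!\!\int_0^11_B(\gamma(t))\,dt\,dm,\qquad
\nu_f(B)=\int\!\!\int_0^11_B(\gamma(t))\big((f\circ\gamma)'(t)\big)^2\,dt\,dm,
\]
and put $Q_f=|df|_g^2\,\mu/(n\sigma)-\nu_f$.

\vspace{.1cm}
Our third claim: \emph{$Q_f\ge0$ for every Lipschitz $f$.}

\vspace{.1cm}
Let $\phi$ be Lipschitz. Apply the second claim to $k^{-1}\phi\cos(kf)$ and $k^{-1}\phi\sin(kf)$, and add. The squares of their differentials sum to $\phi^2df^2+k^{-2}d\phi^2$, both on $X$ and along curves. Letting $k\to\infty$ gives $\int\phi^2\,dQ_f\ge0$, which proves the claim.

\vspace{.1cm}
Our fourth claim: \emph{$\nu=\mu/\sigma$, and $Q_f=0$ for every Lipschitz $f$.}

\vspace{.1cm}
Let $f_i$ be the distance functions from a countable dense set. Each $\gamma\in\mathcal S$ has unit speed, so $\sup_i|(f_i\circ\gamma)'|=1$ almost everywhere \cite[Theorem 4.1.6]{AT}. If $\mu(B)=0$, then $\nu_{f_i}(B)=0$ for all $i$ by the third claim, and hence $\nu(B)=0$. So $\nu$ is concentrated on the sets $K_\alpha$ of (\ref{eq-charts}).

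Fix $\eps\in(0,1)$ and one of these sets. Extend its chart to a Lipschitz map $u=(u_1,\dots,u_n)$ on $X$. On $K_\alpha$ we have $d(x,y)\le(1+\eps)|u(x)-u(y)|$. Thus $|(u\circ\gamma)'(t)|\ge(1+\eps)^{-1}$ for almost every $t$ with $\gamma(t)\in K_\alpha$. Also $|du_i|_g\le1+\eps$ almost everywhere on $K_\alpha$. Therefore, as measures on $K_\alpha$,
\begin{equation}\label{eq-pinch}
(1+\eps)^{-2}\nu\le\sum_i\nu_{u_i}\le\frac1{n\sigma}\sum_i|du_i|_g^2\,\mu\le(1+\eps)^2\frac\mu\sigma.
\end{equation}
Letting $\eps\to0$ gives $\nu\le\mu/\sigma$. Both are probability measures, so they are equal.

Now (\ref{eq-pinch}) shows that $\sum_iQ_{u_i}\le4\eps\mu/\sigma$ on $K_\alpha$. Let $f$ be $1$-Lipschitz. Up to a null set, divide $K_\alpha$ into countably many Borel sets $B$, on each of which $|df-d\langle\xi,u\rangle|_g\le\eps$ for a constant vector $\xi$ with $|\xi|\le2$. By the third claim, $f\mapsto Q_f(B)$ is a nonnegative quadratic form, so its square root is a seminorm. Hence
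\[
Q_f(B)^{1/2}\le\sum_i|\xi_i|\,Q_{u_i}(B)^{1/2}+Q_{f-\langle\xi,u\rangle}(B)^{1/2}
\le(4\sqrt\eps+\eps)\,(\mu(B)/\sigma)^{1/2}.
\]
Squaring, summing over all $B$ and $\alpha$, and letting $\eps\to0$ gives $Q_f=0$.

The fourth claim is the pair of identities in the theorem. Finally, the union of the loops in $\mathcal S$ is a compact set of full $\nu$-measure, and $\spt\nu=\spt\mu=X$. So this union is all of $X$.
\end{proof}

\section{Examples}

\subsection{Only the Fundamental Class Survives}

\begin{example}
Theorem~\ref{thm-cover} fails without a lower bound on the systole. Even when the systoles are bounded below, the homomorphisms $\varphi_j$ need not carry the fundamental group of the limit onto $\pi_1(M_j)$.
\end{example}

\begin{proof}
A flat torus rescaled by $1/j$ is essential and converges to ${\bf0}$. For the second statement, take the manifolds $\mathbb{RP}^3\times\mathbb S^2$ of \cite[Example 4.1]{SS}. They have systole $\pi$ and a simply connected limit. This is consistent with Theorem~\ref{thm-cover}: their classifying maps factor through $\mathbb{RP}^3$, so they are inessential.
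\end{proof}

\subsection{A Minimizing Sequence with No Gromov--Hausdorff Limit}

\begin{example}\label{ex-splines}
Every manifold as in Theorem~\ref{thm-minseq} has a minimizing sequence with no Gromov--Hausdorff convergent subsequence, even after the distances are truncated.
\end{example}

\begin{proof}
Start with any minimizing sequence $g_j$. Choose $j$ disjoint balls of small radius $\rho$ in $(M,g_j)$. In polar coordinates on each ball, add $\chi(t)^2dt^2$ to the metric, where $\chi\ge0$ is smooth, supported in $(\rho/2,\rho)$, and has integral $1$. Lengths increase, so the systole is still at least $1$. The added volume is $O(j\rho^{n-1})$, which is less than $1/j$ for small $\rho$. The $j$ centers are now $1$-separated, so the sequence is not uniformly totally bounded.
\end{proof}

\subsection{Infinitely Many Classes with Finitely Many Values}

\begin{example}
Let $a$ be the fundamental class of $\Z^n$ or of the three dimensional integral Heisenberg group. Then $\sigma(G,ka)$ takes only finitely many values as $k$ ranges over the positive integers.
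\end{example}

\begin{proof}
By Theorem~\ref{thm-discrete}, it suffices to bound these numbers. For $\Z^n$, an endomorphism sends $a$ to $ka$, so (\ref{eq-monotone}) gives a bound. For the Heisenberg group, a bound is given in \cite[Theorem IV]{BB}.
\end{proof}

In the same way, infinitely many of the irreducible classes in \cite[Theorem II]{BB} have exactly the same systolic volume.

\section{Open Questions}

\begin{quest}
Does every class have an extremal space whose tangent norms are Euclidean almost everywhere, or one which is a manifold on a dense open set? The conclusion of Theorem~\ref{thm-equi} provides many geodesics through almost every point, and may be a starting point.
\end{quest}

\begin{quest}
Do Theorems~\ref{thm-exist} and~\ref{thm-discrete} extend to nonorientable manifolds? By \cite{Br}, their systolic volumes depend on a class with twisted coefficients. One would need to carry out the arguments above equivariantly on the orientation cover.
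\end{quest}

\begin{quest}
Is the minimal volume entropy of a homology class of a torsion free hyperbolic group attained by an integral current space? In that problem the systole of a minimizing sequence may tend to zero, so Theorem~\ref{thm-cover} does not apply directly.
\end{quest}

\end{document}
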